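# Erdős–Kac laws and Malle's conjecture for nilpotent extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miller proved an Erdős–Kac theorem for the number of ramified primes in abelian extensions of a number field. We extend it to a large class of nilpotent groups, which over $\mathbb Q$ includes every nilpotent group of odd order with every height. We also obtain the optimal rate of convergence, a local law, and a joint law by ramification type. The proof gives an asymptotic count of the extensions, and so establishes Malle's conjecture for these groups.

## 1. Introduction

Let $k$ be a number field with absolute Galois group $\Gamma$ and group of roots of unity $\mu(k)$. Write $\Gamma_v$ for the local Galois groups, $|\mathfrak p|$ for the norm of an ideal, and $\tau_\mathfrak p$ for a generator of tame inertia, normalised as in §3.

Let $G\neq1$ be a finite nilpotent group of exponent $e$. A *weight* is a class function $w:G\to\mathbb Z_{\ge0}$ that vanishes exactly at $1$ and is invariant under invertible powers. A *height* of weight $w$ is a function $H(\varphi)=\prod_vH_v(\varphi|_{\Gamma_v})$ on $\operatorname{Hom}(\Gamma,G)$, where each $H_v$ is positive and conjugation invariant, and $H_\mathfrak p=|\mathfrak p|^{w(\varphi(\tau_\mathfrak p))}$ for almost all $\mathfrak p$. Examples are the product of the ramified primes, and the discriminant in any faithful transitive permutation representation. Put
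$$a=\min_{g\ne1}w(g),\qquad M=\{g:w(g)=a\},\qquad N=\langle M\rangle .$$

Let $\chi:\Gamma\to(\mathbb Z/e)^\times$ be the cyclotomic character. The group $G\times\chi(\Gamma)$ acts on $G$ by $(y,u)*g=yg^{1/u}y^{-1}$. Its orbits on $G\smallsetminus\{1\}$ are the *ramification types*, and Malle's constant $b(k,G,w)$ is the number of types in $M$. We define
$$b=\max_{\varphi:\Gamma\twoheadrightarrow G}\#\{\text{orbits of }(\varphi,\chi)(\Gamma)\text{ on }M\cap\varphi(\ker\chi)\}.$$
Let $\omega(\varphi)$ be the number of ramified primes. Let $\omega_O(\varphi)$ be the number of primes $\mathfrak p\nmid|G|$ with $\varphi(\tau_\mathfrak p)$ in the type $O$.

### Previous results

Lemke Oliver and Thorne [LOT] proved a central limit theorem for $\omega$ for $S_d$-fields of degree $d\le5$, and left quartic $D_4$-fields open. Miller [M] proved one for abelian $G$, for all $k$ and $H$, without a rate of convergence. He asked for a multivariate version by ramification type.

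For nonabelian nilpotent groups, even the number of extensions is known only in special cases. For the discriminant, Koymans and Pagano [KP1] treated regular $G$ with $N$ central. Alberts, Lemke Oliver, Wang and Wood [ALOWW] treated abelian $N$, and Shankar and Varma [SV] treated octic $D_4$-fields. Alberts and Bucur [AB] treated a list of $2$-groups and products formed from them, and all groups of class two under a Lindelöf-type hypothesis. For the product of ramified primes, Koymans and Pagano [KP2] showed that Malle's constant can be wrong, and formulated conjectures for groups of odd order.

### New results

**Theorem 1.** *Let $G$ be nilpotent, and assume*
$$\gcd\big(|[N,N]|,\,|\mu(k)|\big)=1.\tag{$\ast$}$$
*Choose $\varphi$ uniformly among the surjections $\Gamma\to G$ with $H(\varphi)\le X$, and put $L=\log\log X$.*

*(a) There are $c,\delta>0$ such that the number of these surjections is*
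$$cX^{1/a}(\log X)^{b-1}\big(1+O((\log X)^{-\delta})\big).$$

*(b) Uniformly in $t\in\mathbb R$,*
$$\mathbb P\Big(\frac{\omega(\varphi)-bL}{\sqrt{bL}}\le t\Big)=\frac1{\sqrt{2\pi}}\int_{-\infty}^t\exp(-s^2/2)\,ds+O(L^{-1/2}).$$

*(c) There is an entire function $F$, positive on $(0,\infty)$ and with $F(1)=1$, such that for every $R>1$ and $R^{-1}\le n/(bL)\le R$,*
$$\mathbb P(\omega(\varphi)=n)=\frac{(bL)^n}{n!\,(\log X)^b}\Big(F\Big(\frac n{bL}\Big)+O_R\Big(\frac1L\Big)\Big).$$

*(d) Suppose that $G$ is abelian, or that every element of $M$ has prime order, as is the case for discriminants. Then $b=b(k,G,w)$, and the vector $\big((\omega_O(\varphi)-L)/\sqrt L\big)_{O\subset M}$ converges in law to $b$ independent standard Gaussians.*

By (c), the error term in (b) is optimal. Condition $(\ast)$ holds in the following cases.

* **Every nilpotent group of odd order, of any class, over $\mathbb Q$, with every height.** More generally, it holds whenever $|G|$ is prime to $|\mu(k)|$. Parts (a) and (d) give the strong form of Malle's conjecture for these groups in every transitive representation.
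* **Every abelian group, for all $k$ and $H$.** Thus Theorem 1 contains and sharpens Miller's theorem, and (d) answers his question.
* **Every case in which $N$ is abelian.** This includes quartic $D_4$-fields ordered by discriminant, the case left open in [LOT].

We prove nothing when $(\ast)$ fails, for example for octic $D_4$-fields. The implied constants are ineffective.

### Method

As in [KP1], we describe a homomorphism by its values on inertia generators. It must then satisfy one Frobenius condition at each ramified prime, and we show that these conditions are jointly equidistributed. Cauchy–Schwarz over several primes reduces this to an abelian problem in one prime. That problem is solved by Poitou–Tate duality and Chebotarev's theorem.

The use of cubes of primes is inspired by Smith's method [Sm] and by Host–Kra cube groups [HK]. The duality step is a form of the Poisson summation of [FLN, AO]. The absence of roots of unity plays the same role as in the Scholz–Reichardt construction.

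## 2. Reduction to a generating function

Partition the surjections $\varphi$ according to the nilpotent group $E=(\varphi,\chi)(\Gamma)$. Put $E^0=\varphi(\ker\chi)$ and $M_E=M\cap E^0$. Let $S$ be a large finite set of places, specified in §3. For complex numbers $z=(z_g)_{g\in G}$ that are constant on ramification types, put
$$z(\varphi)=z_1^{\#\{\mathfrak p\in S\text{ ramified}\}}\prod_{\mathfrak p\notin S\text{ ramified}}z_{\varphi(\tau_\mathfrak p)},\qquad \beta(z)=\sum_{g\in M_E}\frac{z_g}{\#(E*g)}.$$
Write $|z|=(|z_g|)_g$.

**Theorem 2.** *Assume $(\ast)$, and fix a group $E$ that occurs and has $M_E\ne\emptyset$. There is an entire function $F_E$, positive when all $z_g>0$, with the following property. For each $R>1$ there is $\delta>0$ such that, uniformly for $R^{-1}\le|z_g|\le R$,*
$$\sum_{\substack{(\varphi,\chi)(\Gamma)=E\\H(\varphi)\le X}}z(\varphi)=F_E(z)X^{1/a}(\log X)^{\beta(z)-1}+O\big(X^{1/a}(\log X)^{\beta(|z|)-1-\delta}\big).$$

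If $M_E=\emptyset$, the sum is $\ll X^{1/(a+1)}(\log X)^{O(1)}$, by (4.1) below with $a+1$ in place of $a$.

*Proof of Theorem 1.* By Shafarevich's theorem [NSW, 9.6.1], every power $G^n$ is a Galois group over $k$. Hence some $G$-extension is linearly disjoint from $k(\mu_e)$. So $E=G\times\chi(\Gamma)$ occurs, and $b\ge1$.

Set all $z_g$ equal to one number $z$ and sum over $E$. This gives (a), and
$$\mathbb E\,z^{\omega}=F(z)(\log X)^{b(z-1)}+O\big((\log X)^{b(|z|-1)-\delta}\big).\tag{2.1}$$
The error is holomorphic and vanishes at $z=1$. By the Schwarz lemma it is $O(|z-1|(\log X)^{-\delta/2})$ on a fixed disc about $1$. So for small real $\theta$,
$$\mathbb E\exp(i\theta\omega)=(1+O(\theta))\exp\big(bL(\exp(i\theta)-1)\big)+O\big(|\theta|(\log X)^{-\delta/2}\big).$$
Esseen's smoothing inequality gives (b), as in Rényi–Turán [RT].

For (c), use Selberg's argument. Apply Cauchy's formula to (2.1) on the circle $|z|=r=n/(bL)$, and write $F(z)=F(r)+F'(r)(z-r)+O(|z-r|^2)$. The linear term integrates to zero. By Stirling's formula, the quadratic term and the error in (2.1) give relative errors $O(1/L)$ and $O(\sqrt L(\log X)^{-\delta})$.

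For (d), we claim that the $E$-orbits on $M_E$ are ramification types. This is clear if $G$ is abelian. On elements of prime order $\ell$, the action factors through $G_\ell\times(\chi(\Gamma)\bmod\ell)$, where $G_\ell$ is the Sylow subgroup. The two factors have coprime orders, so $E$ surjects onto their product. This proves the claim. Hence $b=b(k,G,w)$, and the dominant groups $E$ are those with $M_E=M$. For these, $\beta(z)=\sum_{O\subset M}z_O$. Take $z_O=\exp(it_O/\sqrt L)$ for $O\subset M$, set the other variables equal to $1$, and apply Lévy's theorem. ∎

**Change of notation.** From now on we fix $E$ and write $G,G^0,M$ for $E,E^0,M_E$. The new $N=\langle M\rangle$ is a subgroup of the old one, so $(\ast)$ persists. We also write $\chi$ for the projection $G\to(\mathbb Z/e)^\times$. Its kernel is $G^0$, and $y*g=yg^{1/\chi(y)}y^{-1}$ for $g\in G^0$.

We are counting surjections $\varphi:\Gamma\to G$ with $\chi\circ\varphi=\chi$. Fix one of them, $\varphi_*$. Heights and $z$-weights are computed through the projection to the original group. Put $m_g=1/\#(G*g)$.

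For a finite nilpotent group $P$, write $P=P^\flat\times P^\sharp$, where $P^\flat$ is the product of the Sylow subgroups $P_\ell$ with $\ell\nmid|\mu(k)|$. Condition $(\ast)$ says that $N^\sharp$ is central in $N$. We write $\gamma_d(P)$ for the lower central series, with $\gamma_1(P)=P$.

## 3. A random presentation

Let $\Pi$ be the set of primes dividing $|G|$. A *$\Pi$-group* is a finite nilpotent group whose order has all its prime factors in $\Pi$. Let $\Gamma^{\rm nil}$ be the product of the maximal pro-$\ell$ quotients of $\Gamma$ for $\ell\in\Pi$. For a set of places $T$, let $\Gamma_T$ be the Galois group of the maximal extension unramified outside $T$.

Choose $S$ to contain the archimedean places, the places over $\Pi$, the exceptional places of $H$, and the places ramified in $\varphi_*$. We also require that $\operatorname{Pic}\mathcal O_S=0$, and that
$$\mathcal O_S^\times/\ell\to\prod_{v\in S}k_v^\times/\ell\quad\text{is injective for all }\ell\in\Pi.$$
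This is possible. Once $\operatorname{Pic}\mathcal O_S=0$, the kernel is a finite subgroup of $k^\times/\ell$ that shrinks as $S$ grows. By Chebotarev's theorem, each of its nontrivial elements is removed by adding a suitable prime. Class field theory gives
$$\operatorname{Hom}(\Gamma,\mathbb F_\ell)=\operatorname{Hom}\Big(\Big(\prod_{v\in S}k_v^\times\times\prod_{\mathfrak p\notin S}\mathcal O_\mathfrak p^\times\Big)\Big/\mathcal O_S^\times,\ \mathbb F_\ell\Big).\tag{3.1}$$

Regard $\bar k$ as a subfield of $\mathbb C$. Choose the $k$-embeddings $\iota_v:\bar k\to\bar k_v$ **independently at random**, with respect to Haar measure. For $\mathfrak p\notin S$, fix a Frobenius element $\sigma_\mathfrak p\in\Gamma_\mathfrak p$. Let $\tau_\mathfrak p$ be an inertia element that multiplies the $n$th roots of a uniformiser by $\iota_\mathfrak p(\exp(2\pi i/n))$, for all $n$ prime to $\mathfrak p$.

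For $v\in S$, the *$\ell$-letters at $v$* are the members of a fixed minimal generating set of the maximal pro-$\ell$ quotient of $\Gamma_v$. For $\mathfrak p\notin S$, they are the images of $\tau_\mathfrak p$ and $\sigma_\mathfrak p$ in that quotient.

By (3.1), we can choose a subset of the $\ell$-letters at $S$ that forms a basis of the dual of $\operatorname{Hom}(\Gamma_S,\mathbb F_\ell)$. Call these letters, and those coming from the $\tau_\mathfrak p$, *basic*. Call the other letters *targets*. The following facts hold for every choice of embeddings.

* **(L1)** The basic letters generate $\Gamma^{\rm nil}$, since no nonzero character to $\mathbb F_\ell$ kills them all.
* **(L2)** Given local characters $\Gamma_v\to\mathbb F_\ell$, almost all unramified, some global character agrees with them on all basic letters. Indeed, (3.1) and the injectivity above let us match the $\tau_\mathfrak p$. We then correct by a character of $\Gamma_S$.
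* **(L3)** For each $\ell$-target $t$ at $v$, some character $\Gamma_v\to\mathbb F_\ell$ is nonzero on $t$ and zero on the other letters at $v$.

Let $\mathcal F=\prod_\ell\mathcal F_\ell$, where $\mathcal F_\ell$ is the free pro-$\ell$ group on the basic $\ell$-letters (converging to $1$). Let $\rho:\mathcal F\to\Gamma^{\rm nil}$ be the natural surjection. For each $\ell$-target $t$, choose a preimage $\tilde t\in\mathcal F_\ell$ **independently at random** in its fibre. From now on, $\mathbb E$ denotes expectation over the embeddings and these preimages.

Let $P$ be a $\Pi$-group. A *$P$-labelling* $\alpha$ assigns an element of $P_\ell$ to each basic $\ell$-letter, with almost all values trivial. It defines a homomorphism $\Phi_\alpha:\mathcal F\to P$. At $\mathfrak p\notin S$, it amounts to one label $g_\mathfrak p\in P$. Put $T(\alpha)=S\cup\{\mathfrak p:g_\mathfrak p\ne1\}$.

For a finite set $T\supset S$, let $P^T$ be the product of one copy of $P_\ell$ for each $\ell\in\Pi$ and each $\ell$-target at $T$. Put
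$$Y(\alpha)=(\Phi_\alpha(\tilde t))_t\in P^{T(\alpha)}.$$
The coordinates at a prime $\mathfrak p\notin S$ combine into one element $Y_\mathfrak p\in P$.

Call $\alpha$ *realised* if $\Phi_\alpha$ factors through $\rho$. By (L1), the realised labellings correspond bijectively to $\operatorname{Hom}(\Gamma,P)$. In particular, $\#\operatorname{Hom}(\Gamma_T,P)\ll|P|^{\#T}$ for $P$ of bounded order.

**Lemma 3.** *A labelling $\alpha$ is realised if and only if, for each $v\in T(\alpha)$, the values given by $\alpha$ and $Y(\alpha)$ to the letters at $v$ define a homomorphism $\psi_v:\Gamma_v\to P$.*

*Proof.* Necessity is clear. For sufficiency, take a central subgroup $Z$ of prime order $\ell$. By induction, $\alpha\bmod Z$ is realised by some $\bar\varphi$. The $\psi_v$ lift $\bar\varphi$ at the places in $T(\alpha)$. Elsewhere $\bar\varphi$ is unramified and has an unramified lift $\psi_v$.

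The map $H^2(k,\mathbb F_\ell)\to\prod_vH^2(k_v,\mathbb F_\ell)$ is injective, by restriction to $k(\mu_\ell)$ and the Brauer–Hasse–Noether theorem. So $\bar\varphi$ has a global lift. It differs from the $\psi_v$ by local characters, and by (L2) some twist of it has labelling $\alpha$. ∎

Call a $G$-labelling *admissible* if $\chi\circ\Phi_\alpha=\chi\circ\rho$. This condition does not depend on the random choices, and it forces $g_\mathfrak p\in G^0$. For such $\alpha$, put $h(\alpha)=\prod_{\mathfrak p\notin S}|\mathfrak p|^{w(g_\mathfrak p)}$. Define a function $u_\alpha$ on $G^{T(\alpha)}$ as follows. We set $u_\alpha(Y)=0$ unless

1. $\alpha$ and $Y$ define homomorphisms $\psi_v$ at all $v\in S$;
2. $Y_\mathfrak p*g_\mathfrak p=g_\mathfrak p$ for all $\mathfrak p\in T(\alpha)\smallsetminus S$;
3. $h(\alpha)\prod_{v\in S}H_v(\psi_v)\le X$.

If these hold, $u_\alpha(Y)$ is the $z$-weight of the local data. When $\chi(Y_\mathfrak p)=|\mathfrak p|$, as for $Y=Y(\alpha)$, condition 2 is the tame relation. Lemma 3 therefore gives
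$$\sum_{H(\varphi)\le X}z(\varphi)=\sum_{\substack{\alpha\text{ admissible}\\\text{labels generate }G}}\mathbb E\,u_\alpha(Y(\alpha)).\tag{3.2}$$
Only labellings with $h(\alpha)\le C_0X$ contribute, for a constant $C_0$.

## 4. Analytic tools

Throughout, $C$ denotes a constant depending only on $k,G,H,S,R$, which may change from line to line. All auxiliary groups have order bounded in terms of $|G|$, and all auxiliary fields have degree at most some $D=D(G)$ over $k$. An error is *negligible* if it is $O(X^{1/a}(\log X)^{-2})$. Put $\|T\|=\prod_{\mathfrak p\in T\smallsetminus S}|\mathfrak p|$.

Expanding an Euler product shows that, for squarefree $\mathfrak m$ prime to $S$,
$$\sum_{\substack{h(\alpha)\le C_0X\\ \mathfrak p\mid\mathfrak m\,\Rightarrow\,\mathfrak p\in T(\alpha)}}C^{\#T(\alpha)}h(\alpha)^{-1/a}\ll(\log X)^{C|G|}|\mathfrak m|^{-1/2}.\tag{4.1}$$
Apply this with $2C$ in place of $C$. It shows that, for a large constant $C_1$, labellings with $\#T(\alpha)>C_1L$ contribute negligibly to any of our sums with terms bounded by $C^{\#T(\alpha)}$.

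We use four results from the literature.

**(A)** [T, Theorem III.3.5]. If $0\le f(\mathfrak p)\le C$ and $Q\ge1$, then
$$\sum_{|\mathfrak n|\le Q,\ \mathfrak n\text{ squarefree}}\ \prod_{\mathfrak p\mid\mathfrak n}f(\mathfrak p)\ll\frac Q{\log2Q}\exp\Big(\sum_{|\mathfrak p|\le Q}\frac{f(\mathfrak p)}{|\mathfrak p|}\Big).$$

**(B)** [K, Theorem 13.2]. Let $f:\mathbb N\to\mathbb C$ be multiplicative and bounded by a fixed divisor function. Suppose that for every $A$,
$$\sum_{p\le Q}f(p)\log p=\beta Q+O_A(Q(\log Q)^{-A})\qquad(Q\ge Q_0\ge3).$$
Then for $\log Q\ge(\log Q_0)^2$,
$$\sum_{n\le Q}f(n)=c_fQ(\log Q)^{\beta-1}+O\big((\log Q_0)^{O(1)}Q(\log Q)^{\operatorname{Re}\beta-2}\big).$$
Here $c_f\ll(\log Q_0)^{O(1)}$ is the product $\prod_p(1-1/p)^\beta\sum_jf(p^j)p^{-j}$ divided by the value of the gamma function at $\beta$.

**(C)** Let $\Omega/k$ be Galois of degree at most $D$ and absolute discriminant $\Delta_\Omega$. Let $f$ be a class function on its Galois group, with $|f|\le1$ and mean $\bar f$. Then for all $A,\eta>0$,
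$$\sum_{|\mathfrak p|\le Q}f(\mathrm{Frob}_\mathfrak p)=\bar f\operatorname{Li}(Q)+O_{A,\eta}(Q(\log Q)^{-A})\qquad(\log Q\ge\Delta_\Omega^\eta).$$
Ramified primes are omitted. This is the effective Chebotarev theorem [LO], with the exceptional zero bounded by the theorems of Stark [St] and Siegel.

**(D)** (Lemke Oliver–Smith [LOS, §1.2].) Fix $0<\eta<1$. There are $c>0$ and a set of *exceptional* fields, with $O(\Delta^{2\eta})$ members of discriminant at most $\Delta$, such that the following holds. If $\Omega\neq k$ is Galois over $k$, of degree at most $D$ and not exceptional, then every faithful irreducible character $\psi$ of $\operatorname{Gal}(\Omega/k)$ satisfies
$$\Big|\sum_{|\mathfrak p|\le Q}\psi(\mathrm{Frob}_\mathfrak p)\Big|\le Q\exp(-c\sqrt{\log Q})\qquad\big(Q\ge(\log\Delta_\Omega)^{2+D/(2\eta)}\big).$$

Fix a small $\varepsilon>0$, to be chosen in Lemma 9, and put $X_0=\exp((\log X)^\varepsilon)$. A prime is *large* if its norm exceeds $X_0$.

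Take $\eta=1/(16D)$ in (D), and let $A_1$ be a large constant. For each exceptional field with $\Delta_\Omega>(\log X)^{A_1}$, form the product $\mathfrak m$ of its ramified primes outside $S$. Let $\mathcal B$ be the set of these ideals. Since $\Delta_\Omega\ll|\mathfrak m|^D$,
$$\sum_{\mathfrak m\in\mathcal B}|\mathfrak m|^{-1/4}\ll(\log X)^{-A_1/(8D)}.\tag{4.2}$$

Call $T\supset S$ *good* if $\#T\le2C_1L$, if $\log\|T\|\le(\log X)^2$, and if no member of $\mathcal B$ is supported on $T$. A subset of a good set that contains $S$ is good. For good $T$ we have $C^{\#T}=(\log X)^{O(1)}$. Exponents written $O(1)$ never depend on $A_1$. By (4.1) and (4.2), labellings for which $T(\alpha)$ is not good contribute negligibly once $A_1$ is large.

**Lemma 4.** *Let $T$ be good, and let $\Omega$ and $f$ be as in (C), with $\Omega$ unramified outside $T$. For $Q\ge X_0$ and every $A$,*
$$\sum_{|\mathfrak p|\le Q,\ \mathfrak p\notin T}f(\mathrm{Frob}_\mathfrak p)=\bar f\operatorname{Li}(Q)+O_A(Q(\log X)^{-A}).$$

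*Proof.* Expand $f$ in irreducible characters. Each is a faithful character for some subfield $\Omega'$. If $\Delta_{\Omega'}\le(\log X)^{A_1}$, use (C). Otherwise $\Omega'$ is not exceptional, and (D) applies. ∎

## 5. Varying one prime

Let $V$ be an abelian normal subgroup of a $\Pi$-group $P$ of exponent $n$. Let $T\supset S$ be finite, and let $\bar\varphi:\Gamma_T\to P/V$ be a homomorphism. Then $V$ is a Galois module by conjugation. Put
$$V^*=\operatorname{Hom}(V,\mu_n),\qquad\mathcal X=H^1(\Gamma_T,V^*).$$
Write $\sigma*g=\bar\varphi(\sigma)g^{1/\chi_n(\sigma)}\bar\varphi(\sigma)^{-1}$, where $\chi_n$ is the cyclotomic character modulo $n$.

Suppose $\sigma*g=g$ and $x\in\mathcal X$. The cocycle identity shows that the root of unity $x(\sigma)(g)$ depends only on the class $x$. It also shows that this value is multiplicative in $\sigma$ on the stabiliser of $g$, and is unchanged under $(\sigma,g)\mapsto(\gamma\sigma\gamma^{-1},\gamma*g)$.

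A *local class* $\lambda$ is a choice, for each $v\in T$, of a $V$-conjugacy class of lifts of $\bar\varphi|_{\Gamma_v}$ to $P$. If local classes exist, they form a torsor under $\bigoplus_{v\in T}H^1(k_v,V)$. Let $\langle\ ,\ \rangle$ be the product of the local Tate pairings over $T$, with values in $\mathbb C^\times$.

**Lemma 5.** *Suppose that $\bar\varphi$ has a lift $\Gamma\to P$. There are $\kappa>0$ and unimodular functions $\theta_x$, with $\theta_x(c\lambda)=\langle c,x\rangle\theta_x(\lambda)$, such that the following holds. For $\mathfrak p\notin T$, let $g_\mathfrak p\in V$ satisfy $\sigma_\mathfrak p*g_\mathfrak p=g_\mathfrak p$, with almost all $g_\mathfrak p$ trivial. Then the number of lifts $\varphi$ with local class $\lambda$ and with $\varphi(\tau_\mathfrak p)=g_\mathfrak p$ for all $\mathfrak p\notin T$ is*
$$\kappa\sum_{x\in\mathcal X}\theta_x(\lambda)\prod_{\mathfrak p\notin T}x(\sigma_\mathfrak p)(g_\mathfrak p).$$
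*We have $\kappa,|\mathcal X|\le C^{\#T}$. Neither $\kappa$ nor $\theta_x$ depends on the embeddings outside $T$. If $\lambda$ comes from a lift unramified outside $T$, then $\theta_x(\lambda)=1$ for all $x$.*

*Proof.* Fix a lift $\varphi_0$, with local class $\lambda_0$. It identifies the set of lifts with $Z^1(\Gamma,V)$. By Poitou–Tate duality [NSW, 8.6.10], the image of $H^1(k,V)$ in
$$\bigoplus_{v\in T}H^1(k_v,V)\oplus\bigoplus_{\mathfrak p\notin T}H^1(k_\mathfrak p,V)/H^1_{\rm ur}$$
is the annihilator of $\mathcal X$.

Evaluation at $\tau_\mathfrak p$ identifies the summand at $\mathfrak p\notin T$ with $\{g\in V:\sigma_\mathfrak p*g=g\}$. With the appropriate sign convention, the pairing of $g$ with $x$ is $x(\sigma_\mathfrak p)(g)$. Indeed, $g$ defines a map $\mu_n\to V$ of local Galois modules. Functoriality reduces the formula to the pairing of a uniformiser with an unramified character.

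Orthogonality of characters now gives the count, with
$$\theta_x(\lambda)=\langle\lambda-\lambda_0,x\rangle\prod_{\mathfrak p\notin T}x(\sigma_\mathfrak p)(\varphi_0(\tau_\mathfrak p))^{-1}.$$
Here $\kappa|\mathcal X|$ is the number of cocycles on $\Gamma_T$ whose classes are locally trivial on $T$. The composition factors of $V$ and $V^*$ are of the form $\mathbb F_\ell$ and $\mu_\ell$, so the size bounds follow from (3.1) and Kummer theory. The last two assertions follow from the invariance of $x(\sigma)(g)$ noted above and from the annihilation property. ∎

**Lemma 6.** *Let $T$ be good, and let $\alpha_0$ be a $P$-labelling with $T(\alpha_0)\subset T$. Let $g\in P$ have abelian normal closure $V$, and suppose that $g$ and the labels of $\alpha_0$ generate $P$. For $\mathfrak q\notin T$, let $\alpha_\mathfrak q$ be $\alpha_0$ with the label $g$ added at $\mathfrak q$. Let $Y^{\mathfrak q}\in P^T$ be its target values at $T$, and let $y^\mathfrak q\in P/V$ be its target value at $\mathfrak q$ modulo $V$.*

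*Let $u:P^T\times P/V\to\mathbb C$ satisfy $|u|\le1$, and let $\nu\in(V^\flat)^T$. Then for $X_0\le Q'\le Q$ and every $A$,*
$$\sum_{Q'<|\mathfrak q|\le Q,\ \mathfrak q\notin T}\mathbb E\big[u(Y^\mathfrak q\nu,y^\mathfrak q)-u(Y^\mathfrak q,y^\mathfrak q)\big]\ll_AQ(\log X)^{-A}.$$

*Proof.* We induct on $|V^\flat|$, the case $V^\flat=1$ being trivial. Choose $Z\subset V^\flat$ central in $P$ and of prime order $\ell$. Decompose $u$ under the $(\log X)^{O(1)}$ characters of $Z^T$. The invariant component descends to $P/Z$, where the induction hypothesis applies.

So assume that $u$ transforms by a character $\xi\ne1$ of $Z^T$. Its translate by $\nu$ transforms in the same way. It therefore suffices to bound $\sum_\mathfrak q\mathbb E\,u(Y^\mathfrak q,y^\mathfrak q)$.

*Step 1: reduction to realised labellings.* Condition on the embeddings, and put $U=\Phi_{\alpha_\mathfrak q}(\ker\rho)$. This is a normal subgroup of $P$. The random preimages make $(Y^\mathfrak q,y^\mathfrak q)$ uniform on a coset of $U^T\times UV/V$. Let $u_U$ be the average of $u$ over such cosets. It vanishes if $Z\subset U$. Möbius inversion in the lattice of normal subgroups gives
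$$\mathbb E\,u=\sum_{U\not\supset Z}\ \sum_{U'\subset U}\mu(U',U)\,\mathbb E\big[1_{\Phi_{\alpha_\mathfrak q}(\ker\rho)\subset U'}\,u_U\big].$$
In each term, $Z$ injects into $P/U'$, and $u_U$ descends to $P/U'$ and still transforms by $\xi$. After replacing $P$ by $P/U'$, it suffices to bound
$$\sum_\mathfrak q\mathbb E\big[1_{\alpha_\mathfrak q\text{ realised}}\;u(Y^\mathfrak q,y^\mathfrak q)\big].$$

*Step 2: duality.* If $\varphi$ realises $\alpha_\mathfrak q$, then $\bar\varphi=\varphi\bmod V$ is a surjection $\Gamma_T\to P/V$. There are $(\log X)^{O(1)}$ such surjections. Fix one that has a lift. Its contribution for a given $\mathfrak q$ is
$$\mathbb E\sum_\varphi f_0\big((\varphi|_{\Gamma_v})_{v\in T},\bar\varphi(\sigma_\mathfrak q)\big).$$
Here $\varphi$ runs over the lifts of $\bar\varphi$ that are unramified outside $T\cup\{\mathfrak q\}$ and have $\varphi(\tau_\mathfrak q)=g$. The function $f_0$ is $u$, evaluated at the target values, times the indicator that the basic letters at $T$ have the labels $\alpha_0$.

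Let $K$ be the field cut out by $\bar\varphi$ and $\mu_n$, and put $\Gamma'=\operatorname{Gal}(\bar k/K)$. For each $\varphi$ in the sum, $\varphi(\Gamma')$ is a submodule of $V$ containing $g$, so it equals $V$. Compose each $\iota_v$, for $v\in T$, with an independent Haar-random element of $\Gamma'$. This preserves the law of the embeddings, and conjugates each $\varphi|_{\Gamma_v}$ by a uniform element of $V$. We may therefore replace $f_0$ by its average $f(\lambda,y)$ over local classes.

Now fix the embeddings at $T$. By Lemma 5, the sum over $\varphi$ equals $\kappa\sum_{x\in\mathcal X}\Psi_x(\sigma_\mathfrak q)$, where
$$\Psi_x(\sigma)=1_{\sigma*g=g}\;x(\sigma)(g)\sum_\lambda\theta_x(\lambda)f(\lambda,\bar\varphi(\sigma)).$$
By (L3) and $\xi\neq1$, there is a local character $c$ with values in $Z$ such that $f(c\lambda,y)=\zeta f(\lambda,y)$ for a constant $\zeta\ne1$. So $\Psi_x=0$ unless $\langle c,x\rangle=\zeta^{-1}$. In that case the $\ell$-part of $x$ is nonzero.

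*Step 3: cancellation.* The group $\operatorname{Gal}(K/k)$ is nilpotent. Its prime-to-$\ell$ part acts trivially on $V_\ell$. It acts nontrivially on $\mu_\ell$, because $\ell\nmid|\mu(k)|$. It therefore has no nonzero invariants in $V_\ell^*$, and so
$$H^1(\operatorname{Gal}(K/k),V_\ell^*)=0.$$
Hence, if the $\ell$-part of $x$ is nonzero, $x(\Gamma')$ is a nonzero submodule of $V^*$. Since $g$ generates the module $V$, the character $\gamma\mapsto x(\gamma)(g)$ of $\Gamma'$ is nontrivial. But
$$\Psi_x(\gamma\sigma)=x(\gamma)(g)\,\Psi_x(\sigma)\qquad(\gamma\in\Gamma').$$
Thus every $\Psi_x$ has mean zero.

The function $\Psi_x$ is bounded by $(\log X)^{O(1)}$, and factors through an extension of bounded degree that is unramified outside $T$. Averaging over $\iota_\mathfrak q$ turns it into a class function of $\mathrm{Frob}_\mathfrak q$ with mean zero. Lemma 4 completes the proof. ∎

## 6. Varying several primes

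Let $N'$ be a normal subgroup of $G$, let $I$ be a set of size $d\ge1$, and let $g_i\in N'$ for $i\in I$. Define $\mathbf g_i\in\prod_{J\subset I}G$ to have $J$-coordinate $g_i$ if $i\in J$, and $1$ otherwise. The *cube group* $\Lambda$ is generated by the $\mathbf g_i$ and the diagonal copy of $G$. Let $\Lambda_i$ be the normal closure of $\mathbf g_i$ in $\Lambda$.

**Lemma 7.** *Let $W\in\Lambda$ satisfy $W_J=1$ for all $J\ne I$. Then $W_I\in\gamma_d(N')$. If also $W\in[\Lambda_i,\Lambda_i]$ for some $i$, then $W_I\in\gamma_{d+1}(N')$.*

*Proof.* Define commuting endomorphisms $r_j$ of $\Lambda$ by $(r_jW')_J=W'_{J\smallsetminus\{j\}}$. Then $r_j$ kills $W$ and $\mathbf g_j$, and fixes the diagonal and the other generators. The group $\Lambda_+=\prod_j\Lambda_j$ is generated by the diagonal conjugates of the $\mathbf g_j$. It contains $W$, since $W_\emptyset=1$.

Suppose that $U/U'$ is an abelian subquotient of $\Lambda$, with $U$ and $U'$ stable under all $r_j$. Suppose also that it is generated by elements each of which is fixed by some $r_j$. Then $\prod_j(1-r_j)$ is zero on $U/U'$. If $W\in U$, this operator fixes the class of $W$. So $W\in U$ implies $W\in U'$.

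This applies to $\gamma_s(\Lambda_+)/\gamma_{s+1}(\Lambda_+)$ for $s<d$, because an $s$-fold commutator of generators omits some index. Hence $W\in\gamma_d(\Lambda_+)$.

For the second assertion, put
$$U_0=\Lambda_i,\qquad U_{s+1}=[U_s,\Lambda_+],\qquad \Theta_s=\prod_{s'+s''=s}[U_{s'},U_{s''}].$$
The three subgroups lemma gives $[\Theta_s,\Lambda_+]\subset\Theta_{s+1}$. By bilinearity, $\Theta_s/\Theta_{s+1}$ is generated by commutators of $s+2$ generators of $\Lambda_+$, at least two of which have index $i$. For $s<d-1$, each such commutator omits an index. So $W\in\Theta_0$ implies $W\in\Theta_{d-1}\subset\gamma_{d+1}(\Lambda_+)$. ∎

Let $m$ be one more than the nilpotency class of $G$. Call $g\in M$ *frequent* for $\alpha$ if it labels at least $m$ large primes. For a normal subgroup $B$ of $G$, let $u^B$ denote the average of a function $u$ on $G^T$ over cosets of $B^T$.

**Proposition 8.** *Let $\mathfrak c\subset M$ have normal closure $N'$, and put $B=N'^\flat$. Then*
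$$\sum_\alpha\mathbb E\,(u_\alpha-u_\alpha^B)(Y(\alpha))$$
*is negligible. The sum is over the admissible $\alpha$ whose labels generate $G$ and whose set of frequent elements is $\mathfrak c$.*

*Proof.* We may assume $\mathfrak c\ne\emptyset$, and discard the $\alpha$ with $\#T(\alpha)>C_1L$.

*Step 1: boxes.* Take a set $\mathcal I$ of *slots* with labels $g_i$, in which each element of $\mathfrak c$ occurs $m$ times. Each $\alpha$ arises from a labelling $\alpha_0$ by adding distinct large primes $\mathfrak q_i\notin T_0:=T(\alpha_0)$ with labels $g_i$. The number of such representations of $\alpha$ is determined by $\alpha_0$. Dividing by this number, we may sum over $\alpha_0$ and $\mathbf q=(\mathfrak q_i)$ with a weight at most $1$ that is independent of $\mathbf q$.

Split each variable $\mathfrak q_i$ into ranges $\mathcal Q_i$ of the form $2^jX_0<|\mathfrak q_i|\le2^{j+1}X_0$. For each $\alpha_0$ there are $(\log X)^{O(1)}$ relevant boxes $\mathcal Q=\prod_i\mathcal Q_i$, each of size $\ll(X/h(\alpha_0))^{1/a}$.

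Choose two independent uniform points $\mathbf q^0,\mathbf q^1\in\mathcal Q$. Let $p_{\rm bad}$ be the probability that their coordinates are not all distinct and outside $T_0$, or that adjoining them to $T_0$ gives a set that is not good.

A coincidence has probability $O(LX_0^{-1/2})$. A given squarefree ideal $\mathfrak m_2$ is supported on the coordinates with probability $O(|\mathfrak m_2|^{-1/2})$. Factor each $\mathfrak m\in\mathcal B$ as $\mathfrak m_1\mathfrak m_2$ in all $O(|\mathfrak m|^{1/4})$ ways, where $\mathfrak m_1$ is to be supported on $T_0$. Then (4.1) and (4.2) give
$$\sum_{\alpha_0,\mathcal Q}\#\mathcal Q\ll X^{1/a}(\log X)^{O(1)},\qquad\sum_{\alpha_0,\mathcal Q}\#\mathcal Q\cdot p_{\rm bad}\ll X^{1/a}(\log X)^{O(1)-A_1/(8D)}.$$

Separate the finitely many values of $\prod_{v\in S}H_v$. Then $u_\alpha$ becomes a sum of terms $1_{\mathcal D}(\mathbf q)u(Y)$. Here $\mathcal D$ imposes distinctness and an upper bound on $\prod_i|\mathfrak q_i|$. The function $u$ on $G^{T_0}\times G^{\mathcal I}$ is independent of $\mathbf q$ and bounded by $(\log X)^{O(1)}$. By $(\ast)$, it is invariant under $N^\sharp$ in each slot coordinate.

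Normalise so that $|u|\le1$. By Hölder's inequality, with $A$ and $A_1$ large, it suffices to prove
$$\operatorname*{Avg}_{\mathbf q\in\mathcal Q}1_\mathcal D(\mathbf q)\,\mathbb E\,(u-u^B)(Y)\ll_A(\log X)^{O(1)}\big(p_{\rm bad}+(\log X)^{-A}\big)^{2^{-m}}.\tag{6.1}$$

*Step 2: a filtration.* For $d\ge2$, put
$$\mathbf N_d=\gamma_d(N')^{T_0}\times\gamma_{d-1}(N')^{\mathcal I},$$
and let $u_d$ be the average of $u$ over cosets of $\mathbf N_d$. Since $\mathbf N_{m+1}=1$,
$$u-u^B=(u_2-u^B)+\sum_{d=2}^m(u_{d+1}-u_d).$$

The function $u_2$ descends to $P=G/\gamma_2(N')$, and depends on the slot coordinates only modulo $N'$. Moreover, $u^B$ is the average of $u_2$ over $B^{T_0}$. The normal closure $V_i$ of $g_i$ in $P$ is abelian, and the groups $V_i^\flat$ generate $B/\gamma_2(N')$. Write a translation by $B^{T_0}$ as a product of translations by the $(V_i^\flat)^{T_0}$. Apply Lemma 6 to each factor in the variable $\mathfrak q_i$, with the other primes fixed. This proves the bound (6.1) for $u_2-u^B$.

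Now fix $2\le d\le m$. Let $t$ run over the targets at $T_0$ and over the slots. Apply Fourier analysis on each coset of $\mathbf N_d$. It writes $u_{d+1}-u_d$ as a linear combination, with coefficients of total size $(\log X)^{O(1)}$, of products $\prod_tf_t(Y_t)$ with
$$|f_t|\le1,\qquad f_t(yn)=\xi_t(n)f_t(y)\quad\text{for }n\text{ in the $t$-th factor of }\mathbf N_d.$$
Here $(\xi_t)$ is a nontrivial character of $\mathbf N_d/\mathbf N_{d+1}$. Its order is prime to $|\mu(k)|$, by $(\ast)$ and the $N^\sharp$-invariance of $u$. Fix one such product. We regard functions on $G_\ell$ as functions on $G$ by projection.

Choose $t_*$ with $\xi_{t_*}\ne1$. The successive quotients of the lower central series of $N'$ are generated by commutators of conjugates of elements of $\mathfrak c$. So there are a set $I_*$ of slots, not containing $t_*$, and an iterated commutator $c_*$ such that
$$\xi_{t_*}(c_*)\ne1,$$
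where $c_*$ uses one conjugate of $g_i$ for each $i\in I_*$. (A one-fold commutator is just a conjugate.) If $t_*$ is at $T_0$, then $\#I_*=d$ and we put $I=I_*$. If $t_*$ is a slot, then $\#I_*=d-1$ and we put $I=I_*\cup\{t_*\}$. Choose an index $o\in I_*$.

Fix the primes in the slots outside $I$. Their functions $f_t$ are invariant under $\gamma_d(N')$. We treat them like targets at $T_0$, with $\xi_t$ the trivial character of $\gamma_d(N')$.

*Step 3: Cauchy–Schwarz.* Let $\Lambda$ be the cube group of $(g_i)_{i\in I}$. Label $\mathfrak q_i$ by $\mathbf g_i$ for $i\in I$, and embed all other labels diagonally. Let $W_t(\mathbf q)\in\Lambda$ be the resulting target values. Then $Y_t=W_t(\mathbf q)_I$.

If $t\notin I$, let $\mathcal J_t$ be the set of proper subsets of $I$. If $t\in I$, let it be the set of proper subsets containing $t$. For $J\in\mathcal J_t$, the coordinate $W_t(\mathbf q)_J$ depends only on $(\mathfrak q_i)_{i\in J}$. Put
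$$K_t=\{W\in\Lambda:W_J=1\text{ for all }J\in\mathcal J_t\},\qquad \Xi_t=\begin{cases}[\Lambda_o,\Lambda_o]&t\ne o,\\ \Lambda_o&t=o.\end{cases}$$

We claim that $W\mapsto\xi_t(W_I)$ is a character of $K_t$ that is trivial on $K_t\cap\Xi_t$. For $t\notin I$, this is Lemma 7. For $t\in I$, apply Lemma 7 to the face $\{J:t\in J\}$, which has dimension $d-1$. This shows that the character is defined, and proves the claim if $t\neq o$. Finally, an element of $K_o\cap\Lambda_o$ has $W_J=1$ for every $J\ne I$. So $W_I\in\gamma_d(N')$, which $\xi_o$ kills.

By the claim, we can choose a unimodular function $v_t$ on $\Lambda/\Xi_t$ that transforms under $K_t$ by this character. The ratio $f_t(W_I)/v_t(W)$ is $K_t$-invariant, so it depends only on $(W_J)_{J\in\mathcal J_t}$. Split according to the values of all these coordinates. Then $1_\mathcal D\prod_tf_t(Y_t)$ becomes a sum of $(\log X)^{O(1)}$ terms
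$$\mathcal V(\mathbf q)\prod_{i\in I}b_i(\mathbf q),\qquad\mathcal V(\mathbf q)=1_\mathcal D(\mathbf q)\prod_tv_t(W_t(\mathbf q)),$$
where $|b_i|\le1$ and $b_i$ does not depend on $\mathfrak q_i$. Applying Cauchy–Schwarz once in each variable gives
$$\Big|\operatorname*{Avg}_{\mathbf q}\mathcal V\prod_ib_i\Big|^{2^d}\le\operatorname*{Avg}_{\mathbf q^0,\mathbf q^1}\prod_{\mathbf s\in\{0,1\}^I}\mathcal C^{\sum s_i}\,\mathcal V\big((\mathfrak q_i^{s_i})_{i\in I}\big),\tag{6.2}$$
where $\mathcal C$ is complex conjugation. This holds for every outcome of the random choices. By Jensen's inequality, it remains to show that the expectation of the right side, averaged over the slots outside $I$, is $O_A(p_{\rm bad}+(\log X)^{-A})$.

*Step 4: cancellation in one prime.* Fix all the primes in (6.2) except $\mathfrak q=\mathfrak q_o^0$. Let $T$ consist of $T_0$ and all the fixed primes. At a cost of $O(p_{\rm bad})$, we may assume that $T$ is good and that all the primes are distinct.

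The $2^d$ labellings in (6.2) combine into one labelling with values in
$$\big(\Lambda/[\Lambda_o,\Lambda_o]\big)^{\{0,1\}^I}.$$
The label of $\mathfrak q_i^s$ is $\mathbf g_i$ at the vertices $\mathbf s$ with $s_i=s$, and is trivial at the others. Let $P$ be the group generated by all the labels.

The normal closure $V$ of the label of $\mathfrak q$ has all its coordinates in $\Lambda_o/[\Lambda_o,\Lambda_o]$, so it is abelian. Since $v_o$ is $\Lambda_o$-invariant, the product in (6.2) depends on the target value at $\mathfrak q$ only modulo $V$. The product is therefore a function $u'(Y^\mathfrak q,y^\mathfrak q)$ as in Lemma 6, times the indicator of an interval for $|\mathfrak q|$.

The labels of $\alpha_0$ and of the slots generate $G$. So we can write the conjugating elements in $c_*$ as words in those labels. Form the same commutator in $P$, using the labels of the primes $\mathfrak q_i^0$, and call it $\nu$. It has the following properties.

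* It lies in $V$, because $o\in I_*$.
* Its coordinate at $\mathbf s$ is trivial unless $s_i=0$ for all $i\in I_*$.
* Its coordinate at $\mathbf s=\mathbf 0$ is the image of an element of $K_{t_*}$ whose $I$-coordinate is $c_*$.

Multiply the target value at $t_*$ by $\nu$. If $t_*$ is a slot, this means the value at $\mathfrak q_{t_*}^0$, which is used only at vertices with $s_{t_*}=0$. In either case, only the factor with $\mathbf s=\mathbf 0$ in (6.2) changes, and it is multiplied by $\xi_{t_*}(c_*)$.

Since $\xi_{t_*}$ has order prime to $|\mu(k)|$, a suitable primary component of $\nu$ gives an element of $(V^\flat)^T$ that multiplies $u'$ by a nontrivial root of unity of bounded order. Lemma 6 now shows that the average of $\mathbb E\,u'$ over $\mathfrak q\in\mathcal Q_o$, with the interval cutoff, is $O_A((\log X)^{-A})$. This proves (6.1). ∎

## 7. Proof of Theorem 2

Let $N'\subset N$ be normal in $G$, and let $\pi:\Gamma\to G/N'$ be a surjection compatible with $\chi$. For $g\in N'$, let $f_\pi(\sigma,g)$ be the proportion of elements $y$ of the coset $\pi(\sigma)$ with $y*g=g$. Its mean over $\sigma\in\Gamma$ is $m_g$. Since $N'^\sharp$ centralises $g$, the proportion is the same in each coset of $N'^\flat$ inside $\pi(\sigma)$.

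### Labellings with an infrequent element

**Lemma 9.** *Let $\mathfrak c\subsetneq M$ be contained in $N'$, and put $B=N'^\flat$. If $\varepsilon$ is small enough, then for some $\delta>0$,*
$$\sum_\alpha\mathbb E\,|u_\alpha^B(Y(\alpha))|\ll X^{1/a}(\log X)^{\beta(|z|)-1-\delta}.$$
*The sum is over the admissible $\alpha$ with frequent set $\mathfrak c$ whose labels generate $G/N'$.*

*Proof.* Split $\alpha$ into three parts:

* $\alpha_0$ consists of the labels at $S$ and the primes with labels outside $M$;
* $\alpha_2$ consists of the large primes with labels in $\mathfrak c$;
* $\alpha_1$ consists of the remaining primes, at most $m|G|$ of which are large.

Put $T=T(\alpha_0)\cup T(\alpha_1)$. The series $\sum_{\alpha_0}C^{\#T(\alpha_0)}h(\alpha_0)^{-s}$ converges for $s>1/(a+1)$. So, with negligible error, we may assume that $h(\alpha_0)\le X^{1/2}$ and that $T$ is good.

If $u_\alpha^B(Y(\alpha))\ne0$, the local relations hold modulo $B$. By Lemma 3, $\alpha\bmod N'$ is then realised by a surjection $\pi:\Gamma_T\to G/N'$ compatible with $\chi$. There are at most $C^{\#T}$ such $\pi$. Since the embeddings are independent,
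$$\mathbb E\,|u_\alpha^B(Y(\alpha))|\le C^{\#T}\sum_\pi\ \prod_{\mathfrak p\text{ in }\alpha_2}|z_{g_\mathfrak p}|\,\mathbb E f_\pi(\sigma_\mathfrak p,g_\mathfrak p).$$

Put $Q=(C_0X/h(\alpha_0))^{1/a}$ and $n_1=h(\alpha_1)^{1/a}$. By Lemma 4, partial summation and (A), the sum over $\alpha_2$ is
$$\ll C^{\#T}\frac{Q/n_1}{\log(2Q/n_1)}(\log X)^{\beta_\mathfrak c},\qquad\beta_\mathfrak c=\sum_{g\in\mathfrak c}m_g|z_g|\le\beta(|z|)-\frac1{R|G|}.$$

To sum over $\alpha_1$, give each of its large primes an extra weight $\varepsilon$. This costs a factor at most $\varepsilon^{-m|G|}$. Since $\log\log X_0=\varepsilon L$, estimate (A) gives
$$\sum_{n_1\le Q'}C^{\#T(\alpha_1)}\ll_\varepsilon\frac{Q'}{\log2Q'}(\log X)^{C'\varepsilon}\qquad(1\le Q'\le Q),$$
with $C'$ independent of $\varepsilon$.

Sum dyadically over $n_1$, using $\sum_{j=1}^J\frac1{j(J+1-j)}\ll\frac{\log 2J}J$ and $\log Q\asymp\log X$. Then sum over $\alpha_0$. The total is
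$$\ll X^{1/a}(\log X)^{\beta_\mathfrak c-1+C'\varepsilon}L.$$
Choose $\varepsilon$ with $C'\varepsilon<1/(2R|G|)$. ∎

### The main term

Put $B=N^\flat$ and
$$\mathcal M=\sum_{\substack{\alpha\text{ admissible}\\\text{labels generate }G/N}}u_\alpha^B(Y(\alpha)).$$
Split (3.2) according to the frequent set $\mathfrak c$. By Proposition 8 and Lemma 9, the terms with $\mathfrak c\ne M$ lie within the error term of Theorem 2. By Lemma 9 with $N'=N$, so do the terms of $\mathbb E\,\mathcal M$ with $\mathfrak c\neq M$. When $\mathfrak c=M$, the labels generate $G$ if and only if they generate $G/N$. Proposition 8 therefore shows that (3.2) equals $\mathbb E\,\mathcal M$ up to an acceptable error.

We evaluate $\mathcal M$, uniformly in the random choices. Expand the average defining $u_\alpha^B$ and apply Lemma 3 to $G/B$. Then $\mathcal M$ counts homomorphisms $\bar\varphi:\Gamma_{T(\alpha)}\to G/B$ together with local lifts to $G$ at the places of $T(\alpha)$. Each collection of height at most $X$ is counted with its $z$-weight divided by $|B^{T(\alpha)}|$.

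Group the terms according to triples $(T,\pi,\psi)$, where:

* $T$ consists of $S$ and the primes with nontrivial label outside $M$;
* $\pi=\bar\varphi\bmod N$ is a surjection $\Gamma_T\to G/N$ compatible with $\chi$;
* $\psi=(\psi_v)_{v\in T}$ is the collection of local lifts at $T$.

Write $z(\psi)$ and $H(\psi)$ for the weight and height of $\psi$. For each $T$ there are at most $C^{\#T}$ pairs $(\pi,\psi)$, and
$$\|T\|^{a+1}\ll H(\psi)\ll\|T\|^C.$$
At a prime $\mathfrak p\notin T$ with label $g\in M$, the normalised sum over the lifts of Frobenius is $f_\pi(\sigma_\mathfrak p,g)$.

The group $V=N/B$ is abelian, so we can count the $\bar\varphi$ above $\pi$ by Lemma 5. We omit those $\pi$ that have no lift to $G/B$. Let $\lambda$ be the local class of $\psi\bmod B$, and let $\#\lambda$ be the number of collections in that class. Conjugation by $N$ at each place permutes the $\psi$ and preserves their weights and heights. We may thus average over $\lambda$, and obtain
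$$\mathcal M=\sum_{T,\pi,\psi}\frac{\kappa\,z(\psi)}{|B^T|\,\#\lambda}\sum_{x\in\mathcal X}\theta_x(\lambda)\sum_{\substack{|\mathfrak n|\le(X/H(\psi))^{1/a}\\\mathfrak n\text{ squarefree, prime to }T}}\ \prod_{\mathfrak p\mid\mathfrak n}A_x(\sigma_\mathfrak p),\tag{7.1}$$
where
$$A_x(\sigma)=\sum_{g\in M}z_g\,f_\pi(\sigma,g)\,x(\sigma)(gB).$$
This is a class function. It factors through an extension of bounded degree that is unramified outside $T$.

For $g\in M$, the map $(y,\sigma)\mapsto x(\sigma)(gB)$ is a character of the group
$$\{(y,\sigma)\in G\times_{G/N}\Gamma:\ y*g=g\}.$$
Let $M_x$ be the set of $g\in M$ for which this character is trivial. The mean of $A_x$ is then
$$\beta_x(z)=\sum_{g\in M_x}m_gz_g.$$
If $M_x=M$, then $A_x=A_0$ and $\beta_x=\beta$. Otherwise $|\beta_x(z)|\le\beta(|z|)-1/(R|G|)$.

The terms of (7.1) with a given $T$ are trivially
$$\ll C^{\#T}\|T\|^{-1-1/a}X^{1/a}(\log X)^C.$$
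So those with $\|T\|>(\log X)^{A_2}$ are negligible for a large constant $A_2$.

For the remaining $T$, group the ideals $\mathfrak n$ by norm and apply (B). By (C), its hypothesis holds with $\log Q_0\asymp\|T\|^\eta$, for any fixed $\eta>0$. Taking $\eta$ small, the innermost sum in (7.1) is
$$\Big(\frac X{H(\psi)}\Big)^{1/a}(\log X)^{\beta_x(z)-1}\Big(c_{T,\pi,x}(z)+O\Big(\frac{\|T\|^{1/(2a)}}{\log X}\Big)\Big).$$
Here $c_{T,\pi,x}(z)$ is entire, since its Euler product converges locally uniformly in $z$. It is $O(\|T\|^{1/(2a)})$ on bounded sets.

The series $\sum_TC^{\#T}\|T\|^{-1-1/(2a)}$ converges, with a power saving in its tail. We may therefore sum these estimates and extend the main term to all $T$. The terms with $M_x\ne M$ go into the error. Those with $M_x=M$ give, after taking expectations, $F_E(z)X^{1/a}(\log X)^{\beta(z)-1}$ with $F_E$ entire.

It remains to prove positivity. Suppose that all $z_g>0$. Each triple $(T,\pi,\psi)$ contributes a weighted count to (7.1), so its contribution to $F_E(z)$ is nonnegative. Consider
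$$T=S,\qquad\pi=\varphi_*\bmod N,\qquad\psi=(\varphi_*|_{\Gamma_v})_{v\in S}.$$
By Lemma 5, $\kappa>0$ and $\theta_x(\lambda)=1$ for all $x$. Every $x$ with $M_x=M$, including $x=0$, contributes the same positive multiple of a convergent Euler product with positive value. Hence $F_E(z)>0$. This proves Theorem 2, and with it Theorem 1. ∎

**Remark (the leading constant).** Return to the notation of §1. Suppose that $N=G$, that $|G|$ is prime to $|\mu(k)|$, and that the hypothesis of (d) holds. Then only $E=G\times\chi(\Gamma)$ contributes to the main term, and $V=1$ in (7.1). By (3.1), there are $\dim_{\mathbb F_\ell}\mathcal O_S^\times/\ell=\#S-1$ targets at $S$ for each $\ell$ dividing $|G|$. So (7.1) gives the Malle–Bhargava constant
$$c=\frac{|G|}{a^{b-1}(b-1)!}\lim_{s\to1^+}(s-1)^b\prod_v\frac1{|G|}\sum_{\psi_v:\Gamma_v\to G}H_v(\psi_v)^{-s/a}.$$
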